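# On the determination of Kerr–de Sitter spacetimes by a single horizon

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study smooth stationary vacuum regions with positive cosmological constant, bounded by finitely many bifurcate horizons, in which no orbit of the stationary vectorfield is an incomplete null geodesic. We prove that if one bifurcate sphere carries the data of a subextremal Kerr–de Sitter horizon, then the whole region is Kerr–de Sitter. For nonzero rotation it suffices that the data be $C^0$-close to those of Kerr–de Sitter, relative to bounds on the geometry. We assume neither analyticity nor any information on the number or the data of the other horizons. The results cover the full subextremal range, including the case where the two ergoregions merge.

## 1. Introduction

Fix $\Lambda>0$. We consider four-dimensional Lorentzian solutions of
$$\operatorname{Ric}(g)=\Lambda g \tag{1.1}$$
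that admit a stationary Killing vectorfield $T$. The Kerr–de Sitter rigidity conjecture, stated in [F], predicts that a regular stationary black hole of this kind belongs to the Kerr–de Sitter family. Some restriction is needed, because of the Nariai solutions and the static solutions with additional horizons found in [LR, Mc]. As for $\Lambda=0$, the main difficulty in the smooth category is the ergoregion, where $T$ is spacelike and the metric need not be analytic.

### 1.1. Kerr rigidity: a review

For $\Lambda=0$, Ionescu and Klainerman [IK1] proved uniqueness of Kerr under a compatibility condition on the bifurcate sphere. Alexakis, Ionescu and Klainerman constructed the Hawking vectorfield near the horizon [AIK1] and proved uniqueness for small perturbations of Kerr [AIK2]. More recently, Radu [Ra] replaced smallness by the absence of trapped null geodesics orthogonal to $T$. Huang, Li, Li and Zhu [HLLZ] derived the compatibility condition of [IK1] from global hypotheses. Their proof uses the Harrison transformation, which is not available when $\Lambda\neq0$.

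### 1.2. Kerr–de Sitter rigidity

Fang [F] proved three theorems for $\Lambda>0$. Each compares the solution with Kerr–de Sitter from both sides.

- Compatibility conditions on both bifurcate spheres imply that the region is Kerr–de Sitter.
- Compatibility on one sphere, together with smallness of the Mars–Simon tensor on the opposite part of the region, gives the same conclusion.
- Smallness throughout the region implies axisymmetry.

All three also assume that $T$ is timelike on a hypersurface separating the horizons. For the vectorfield $\partial_t$ of Kerr–de Sitter, whose Mars–Simon tensor vanishes, this means that the two ergoregions are disjoint. It fails in part of the subextremal range.

We show that one sphere is enough, and that compatibility there need only be approximate. Call an orbit of $T$ *singular* if it is an incomplete null geodesic.

**Theorem 1.1** (Rough version of Theorems 2.1 and 2.2). *Consider a smooth stationary vacuum region without singular orbits, bounded by finitely many bifurcate horizons. If one bifurcate sphere is sufficiently close to a bifurcate sphere of a rotating subextremal Kerr–de Sitter spacetime, then the region is exactly Kerr–de Sitter.*

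The proof has four steps.

1. With exact data, we construct an isometry near the given sphere and extend it by unique continuation. This stops at an intermediate radius, beyond which pseudoconvexity has the wrong sign. However, $T$ is timelike along the entire rotation axis. We continue the isometry along the axis, show that it arrives at another horizon, and extend it backwards from there.
2. We prove that stationary perturbations of Kerr–de Sitter are axisymmetric. When the ergoregions merge, null geodesics orthogonal to $T$ are trapped, and no pseudoconvex foliation crosses them. We use the symmetry already constructed on one side to produce a hypersurface ruled by trapped geodesics, and then reach this hypersurface from both sides.
3. We identify the axisymmetric perturbations by a maximum principle for the difference of two eigenvalues of the Weyl tensor.
4. A compactness argument reduces approximate data to the previous steps.

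### 1.3. Remarks on the literature

Hintz [Hi] deduced perturbative uniqueness for slow rotation from nonlinear stability. In the full subextremal range, the stability theorem of [HPV] is conditional on mode stability, which we do not use. Tian [Ti] classified static axisymmetric solutions on $\mathbb S^2\times[0,1]$.

Alexakis [Al2] extends the rotational symmetry of the horizon without smallness, and also discusses $\Lambda\ne0$. His main theorems assume that all horizons rotate, that the ergosurface is regular and timelike, and that horizons correspond to components of the ergoregion. His uniqueness statements concern $\Lambda=0$.

We use the Carleman estimates of [IK1, AIK1, AIK2], and the wave-transport approach to comparing two metrics, which goes back to [Al1]. The radial analysis in Section 3.4 is close to that of Petersen and Vasy [PV]. Photon surfaces appear as boundaries of domains of symmetry in [Ra], and the persistence of normally hyperbolic trapping was used for black holes in [WZ]. The eigenvalue identities of Section 6 are due to Derdziński [De]. Maximum principles for these eigenvalues were used in the Riemannian and static settings in [BL, LS, Ti]. The horizon computation in Section 6.2 is a case of the local no-hair theorem of [DLP]. The use of the twist potential on an ergosurface follows [Ha, Al2].

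### 1.4. Overview

Section 2 states the results and Section 3 collects the tools. Sections 4 to 7 carry out the four steps above.

## 2. The main theorem

### 2.1. Main assumptions

**Stationarity.** Let $(\mathcal N,g)$ be a smooth, oriented and time-oriented solution of (1.1) with a Killing vectorfield $T$. Let $\Sigma\subset\mathcal N$ be a compact connected spacelike hypersurface with boundary, with future unit normal $n$. We assume that the lapse $-g(T,n)$ is positive on the interior $\Sigma^\circ$.

The *stationary region* is the Killing development $\mathbf E=\mathbb R\times\Sigma^\circ$, on which $T$ generates the translations of the first factor. If the orbits of $T$ through $\Sigma^\circ$ are complete and meet it only once, then $\mathbf E$ is their union. We identify $T$-invariant subsets of $\mathbf E$ with subsets of $\Sigma^\circ$.

**Smooth bifurcate spheres.** The boundary of $\Sigma$ consists of spheres $S_1,\dots,S_m$, to which $T$ is tangent. The two null hypersurfaces normal to each $S_j$ are non-expanding near $S_j$. We allow $T$ to vanish on any of the spheres.

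The *data* of $S_j$ are its induced metric $\gamma$ and the curvature two-form $\varpi$ of its normal bundle. A pair $(g,T)$ satisfying the two assumptions above is called a *regular stationary solution*.

**No singular orbits.** An orbit of $T$ is singular precisely when $\nabla_TT=\kappa T$ on it with $\kappa\neq0$. We will use the following condition.

**(NS)** $\mathbf E$ contains no singular orbit.

**Quantitative bounds.** Fix a compact neighborhood of $\Sigma$ in $\mathcal N$ and an auxiliary Riemannian metric. Let $\mathsf A=(\mathsf A_k)_{k\ge0}$ be positive numbers. A regular stationary solution *obeys the bounds* $\mathsf A$ if:

- the $C^k$ norms of $g$, $g^{-1}$ and $T$ on that neighborhood are at most $\mathsf A_k$;
- the induced metric on $\Sigma$ is at least $\mathsf A_0^{-1}$, and the lapse is at least $\mathsf A_0^{-1}\operatorname{dist}(\cdot,\partial\Sigma)$;
- the null hypersurfaces above are non-expanding within distance $\mathsf A_0^{-1}$ of $\partial\Sigma$.

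By Arzelà–Ascoli, such solutions form a compact set for smooth convergence near $\Sigma$.

**Technical assumption.** Let $(\gamma_0,\varpi_0)$ be the data of the event or the cosmological bifurcate sphere of a subextremal Kerr–de Sitter spacetime with parameters $(M,a)$. We use one of two conditions, both on $S_1$ alone.

**(H1)** Under some diffeomorphism, the data of $S_1$ equal $(\gamma_0,\varpi_0)$.

**(H2)** Under some diffeomorphism, the data of $S_1$ satisfy $|\gamma-\gamma_0|_{\gamma_0}+|\varpi-\varpi_0|_{\gamma_0}\le\varepsilon$.

### 2.2. Statement of the main theorem

We write $\mathbf E_{M,a}$ for the Kerr–de Sitter region between the event and cosmological horizons.

**Theorem 2.1.** *If a regular stationary solution satisfies* (NS) *and* (H1), *then $m=2$ and $\mathbf E$ is isometric to $\mathbf E_{M,a}$.*

**Theorem 2.2.** *Let $(M,a)$ be subextremal with $a\neq0$, and fix $\Sigma\subset\mathcal N$ and bounds $\mathsf A$. There is $\varepsilon>0$ with the following property. If a regular stationary solution obeys the bounds $\mathsf A$ and satisfies* (NS) *and* (H2), *then $\mathbf E$ is isometric to $\mathbf E_{M',a'}$ for some subextremal $(M',a')$.*

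The proof of Theorem 2.2 uses a perturbative result which does not require (NS).

**Theorem 2.3.** *Let $(g,T)$ be a regular stationary solution whose stationary region is a subextremal $\mathbf E_{M,a}$ with $a\ne0$, and fix bounds $\mathsf A$. Every regular stationary solution that obeys these bounds and is sufficiently $C^0$-close to $(g,T)$ has a subextremal Kerr–de Sitter stationary region.*

**Remark 2.4.** Fang's condition (E1), with his standing assumptions, implies (H1). Indeed, he shows in [F, §7.1] that the Mars–Simon tensor then vanishes on the sphere. In his notation, $y$ is constant there, the Weyl eigenvalue is determined by $b(y+iz)^{-3}$, the field $T$ is the rotated gradient of $z$, and
$$(y^2+z^2)|\nabla z|^2=k-cz^2-\tfrac\Lambda3z^4 .$$
These relations give the Kerr–de Sitter data, with $y+iz=(r+ia\cos\theta)/(1+\Lambda a^2/3)$.

**Remark 2.5.** Condition (NS) does not appear in [F]. It takes the place of the conditions imposed there on the second horizon, but involves no comparison with Kerr–de Sitter. By Lemma 3.1 it is necessary for the conclusions of Theorems 2.1 and 2.2. It follows from the nontrapping hypothesis of [Ra], and also from the ergosurface hypothesis of [Al2].

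The constant $\varepsilon$ is obtained by compactness and is not explicit. We do not prove the rigidity conjecture without any condition on a horizon.

## 3. Geometric preliminaries

### 3.1. Notation

We write $\chi=g(T,T)$, and a dot denotes the complex bilinear extension of $g$. Let $\mathcal W$ be the Weyl operator on complex self-dual two-forms. Our sign convention is that the curvature operator of de Sitter space is $\Lambda/3$.

We regard two-forms as endomorphisms. A simple eigenvalue $\lambda$ of $\mathcal W$ has an eigenform $J$ with $J^2=-1$. It determines a timelike plane $\Pi$, such that $J$ preserves the complexification of $\Pi$ and rotates $\Pi^\perp$ by a right angle. We say that $\mathcal W$ is of *type D* if it equals $-\lambda/2$ on $J^\perp$.

Suppose that a nontrivial Killing field vanishes at a point where $\lambda$ is simple. Its derivative acts on self-dual forms by a nonzero skew map commuting with $\mathcal W$. This map must annihilate $J$ and rotate $J^\perp$. Hence the derivative preserves $\Pi$, and $\mathcal W$ is of type D at that point.

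### 3.2. Killing vectorfields

We use three known facts.

**(K1)** The 1-jet of a Killing field satisfies a linear ordinary differential equation along every curve, called Killing transport.

**(K2)** A solution of (1.1) is analytic wherever it has a timelike Killing field [MzH]; the cosmological term is of lower order and does not affect the proof. In an analytic region, local Killing fields continue along every path [No]. A local isometry between analytic regions continues along a path as long as its 1-jet stays in a compact set. On simply connected sets these continuations are single valued.

**(K3)** Near each $S_j$ there is a Killing field $K_j$, the *Hawking vectorfield*. It commutes with $T$, vanishes on $S_j$, and its derivative there is a unit boost of the normal plane. The size of the neighborhood depends only on the bounds $\mathsf A$. See [AIK1] for $\Lambda=0$ and [F, §§8.1–8.3] for $\Lambda>0$; the proofs use only the geometry near $S_j$.

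Along $\Sigma$, the function $-g(K_j,K_j)$ is a smooth positive multiple of $\operatorname{dist}(\cdot,S_j)^2$. Thus $K_j$ is timelike on a $T$-invariant *collar*
$$\mathcal C_j=\{0<-g(K_j,K_j)<\delta_0\}\subset \mathbf E,$$
and the metric is analytic there.

**Lemma 3.1.** *No singular orbit meets an open set carrying a timelike Killing field $K$ that commutes with $T$.*

*Proof.* On such an orbit $T$ is null and $0=T\,g(T,K)=\kappa\,g(T,K)$. A nonzero null vector cannot be orthogonal to a timelike one. ∎

### 3.3. Pseudoconvexity and unique continuation

A $T$-invariant $C^2$ function $h$ with spacelike gradient is *$T$-pseudoconvex* at $p$ if
$$\nabla^2h(k,k)<0\quad\text{for every null } k\ne0 \text{ in } \mathcal P_h:=T^\perp\cap\ker dh .$$
The condition is vacuous where $T$ is timelike. On compact sets it is stable under small perturbations of $g$ in $C^1$ and of $h$ in $C^2$.

Near a bifurcate sphere we use Gaussian null coordinates. We follow the generators of one null hypersurface, and then the conjugate null geodesics issuing from its affine cross-sections.

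**Lemma 3.2** ([IK1, AIK1, AIK2]; see also [F, §§3.5, 8.3, 8.4]). *Let $G$ be a smooth vectorfield, and let $\Phi,\Psi$ be smooth vector-valued functions with*
$$|\Box_g\Phi|+|G\Psi|\le C\,(|\Phi|+|\partial\Phi|+|\Psi|). \tag{3.1}$$

(a) *Suppose that $h$ is $T$-pseudoconvex at $p$, that $Gh(p)\ne0$ and $T\Phi=0$, and that $\Phi,\Psi$ vanish on $\{h<h(p)\}$. Then they vanish near $p$.*

(b) *Suppose that $G$ is the transversal geodesic field of Gaussian null coordinates near a bifurcate sphere $S$, and that $\Phi,\Psi$ vanish on both null hypersurfaces. Then they vanish near $S$ in the two wedges spacelike to $S$.*

The references state (a) for smooth weights and a quantitative form of pseudoconvexity. That form follows from ours by Finsler's lemma on pairs of quadratic forms. A $C^2$ function $h$ may be replaced by its second-order Taylor polynomial plus a small positive quadratic.

**Proposition 3.3.** *Consider solutions of* (1.1).

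(a) *Let $h$ be $T$-pseudoconvex at $p$. A Killing field on $\{h<h(p)\}$ commuting with $T$ extends near $p$. The same holds for a local isometry into another solution, if it is smooth up to $\{h=h(p)\}$ and carries $T$ to a Killing field of the target.*

(b) *Two non-expanding bifurcate horizons whose spheres have the same data are isometric near those spheres.*

*Proof.* For Killing fields, (a) follows from Lemma 3.2(a) and the wave-transport system of [IK2], whose version for $\Lambda>0$ is in [F, §8.2].

For an isometry, choose a $T$-invariant geodesic field $G$ transversal to the level sets of $h$. Extend the map so that it sends the integral curves of $G$ to geodesics, and let $g'$ be the pulled back metric. Then $g'=g$ on $\{h<h(p)\}$. Moreover $T$ is Killing and $G$ is geodesic for both metrics.

In (b), equality of the data and simple connectivity give an isometry of the normal bundles preserving their connections. We use it to identify Gaussian null coordinates. By the Raychaudhuri equation both null hypersurfaces are shear free, so the characteristic initial data agree. Hence $g=g'$ in the causal future and past of the sphere [Re, CP]. Again $G$ is geodesic for both metrics.

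In either case, take orthonormal frames $e_a$ and $e'_a$ that agree on a transversal hypersurface and are parallel along $G$ for $g$ and $g'$ respectively. In (a), take them $T$-invariant. The components $G^a$ are the same in the two frames. With $k_a{}^b=e_a(G^b)+G^c\Gamma_{ac}{}^b$, the connection and curvature components satisfy
$$[G,e_a]=-k_a{}^be_b,\qquad G(\Gamma_{ab}{}^c)=G^dR_{dab}{}^c-k_a{}^d\,\Gamma_{db}{}^c .$$
The curvature satisfies $\Box\mathrm{Riem}=\mathrm{Riem}*\mathrm{Riem}+2\Lambda\mathrm{Riem}$. In the frame, this expresses $\eta^{ab}e_ae_bR$ as a universal polynomial in $\Gamma$, $e(\Gamma)$, $R$ and $e(R)$.

Let $\Phi=R-R'$, and let $\Psi$ consist of $e-e'$, $\Gamma-\Gamma'$ and their first derivatives. Subtracting the equations for $g$ and $g'$, and differentiating the transport equations once, gives (3.1). Lemma 3.2 then gives $e=e'$. ∎

Killing fields and isometries are determined by their germs, so these local extensions patch. Therefore they extend through any compact family of $T$-pseudoconvex level sets, provided that isometries stay smooth up to each level.

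### 3.4. The Kerr–de Sitter spacetime

Set $\Xi=1+\Lambda a^2/3$, $x=a\cos\theta$, $q=r+ix$, and
$$\Delta=(r^2+a^2)\big(1-\tfrac\Lambda3r^2\big)-2Mr,\qquad \Delta_\theta=1+\tfrac\Lambda3x^2,\qquad \Theta=(a^2-x^2)\Delta_\theta .$$
*Subextremal* means that $M>0$ and that $\Delta$ has simple zeros $0<r_1<r_2$ with $\Delta>0$ between them. On $\mathbf E_{M,a}=\mathbb R_t\times(r_1,r_2)\times\mathbb S^2$,
$$|q|^2g^{-1}(\xi,\xi)=\Delta\xi_r^2+\Delta_\theta\xi_\theta^2+\frac{\Xi^2(a\sin^2\theta\,\xi_t+\xi_\phi)^2}{\Delta_\theta\sin^2\theta}-\frac{\Xi^2((r^2+a^2)\xi_t+a\xi_\phi)^2}{\Delta}.$$
The Weyl operator is of type D. For a suitable orientation $\lambda=2M/q^3$, and $\nabla r\in\Pi$, $\nabla x\in\Pi^\perp$. On any connected open set the Killing fields are spanned by $\partial_t,\partial_\phi$ if $a\neq0$, and by $\partial_t$ and the rotations if $a=0$.

The horizon $r=r_i$ is generated by $K_i^0=\partial_t+a(r_i^2+a^2)^{-1}\partial_\phi$. We allow any stationary field
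$$T=\partial_t+\beta\partial_\phi=K_i^0+\Omega_i\partial_\phi,\qquad\beta\in\mathbb R .$$
Each of these is timelike on the axis. At every point, $\partial_t+c\,\partial_\phi$ is timelike for a suitable constant $c$, so (NS) holds by Lemma 3.1.

Put $P(s)=\Xi\,(a-\beta(s+a^2))$. On covectors with $\xi(T)=0$, the symbol above becomes
$$H=\Delta\xi_r^2+\Delta_\theta\xi_\theta^2+\big(B(\theta)-U(r)\big)\xi_\phi^2, \tag{3.2}$$
where
$$U=\frac{P(r^2)^2}{\Delta},\qquad B=\frac{\Xi^2(1-a\beta\sin^2\theta)^2}{\Delta_\theta\sin^2\theta}.$$
At $\xi_r=0$ we have $\{H,\{H,r\}\}=2\Delta U'\xi_\phi^2$. Hence, for a smooth function $\mu$,
$$\nabla^2r(k,k)=\mu\,g(k,k)+\frac{\Delta U'}{2|q|^4}\,g(k,\partial_\phi)^2,\qquad k\in\mathcal P_r. \tag{3.3}$$
By (3.2), $g(k,\partial_\phi)\neq0$ whenever $k\in\mathcal P_r$ is null and nonzero.

**Lemma 3.4.** *There is $r_*\in[r_1,r_2]$ such that $r$ is $T$-pseudoconvex for $r<r_*$ and $-r$ is $T$-pseudoconvex for $r>r_*$. Either $P(r_*^2)=0$, or $r_*$ is an interior point with $U(r_*)>0$, $U'(r_*)=0$ and $U''(r_*)>0$.*

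*Proof.* If $P\equiv0$, then $T$ is timelike and any $r_*$ will do. Otherwise let $s=r^2$ and $D(s)=\Delta(\sqrt s)$. Then
$$(2DD''-D'^2)'=2DD'''=-\tfrac32MD\,s^{-5/2}<0 .$$
Since $2DD''-D'^2<0$ at $s=r_1^2$, the function $Q=\sqrt D$ satisfies $Q''<0$ on $(r_1^2,r_2^2)$. Let $W=P'Q-PQ'$. Then $dU/ds=2PW/Q^3$, and $W'=-PQ''$ has the sign of $P$.

Suppose $P$ vanishes at $s_*\in[r_1^2,r_2^2]$, and change its sign so that $P'>0$. Then $W(s_*)\ge0$ and $W$ increases away from $s_*$. So $PW$ has the sign of $s-s_*$.

If $P$ has no zero in this interval, take $P>0$. Then $W'>0$ and $W$ runs from $-\infty$ to $+\infty$, so it has one simple zero $s_*$. In both cases the lemma follows from (3.3). ∎

## 4. Extension of the isometry using (H1)

We prove Theorem 2.1 when $S_1$ has the data of the sphere $r=r_1$. The other case follows by reversing the radial direction.

### 4.1. Control of local isometries

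We measure vectors in $\mathbf E$ with the $T$-invariant Riemannian metric that equals $g+2n^\flat\otimes n^\flat$ along $\Sigma$.

**Lemma 4.1.** *Let $I\subset(r_1,r_2)$ be compact. All local isometries from open subsets of $\{r\in I\}\subset\mathbf E_{M,a}$ to $\mathbf E$ have uniformly bounded differentials. Their images project into a fixed compact subset of $\Sigma^\circ$.*

*Proof.* Let $\mathcal K\subset\Sigma$ be the closure of the projected images. On $\mathcal K$ we have $(\mathcal W-\lambda)(2\mathcal W+\lambda)=0$, with $|\lambda|$ bounded below. So $\lambda$ is simple there, and $\lambda$ and $\Pi$ are smooth near $\mathcal K$.

Let $\mathsf m$ be the component of $\nabla\lambda$ in $\Pi$. It is bounded on $\mathcal K$. In the model $\mathsf m=-3\lambda q^{-1}\nabla r$, so $g(\mathsf m,\bar{\mathsf m})\ge c>0$ on $\mathcal K$. Hence the images of $\nabla r/|\nabla r|$ are bounded, and so are the unit timelike vectors of $\Pi$ orthogonal to them. This bounds the differentials.

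At a point of $\mathcal K\cap S_j$, the boosts generated by $K_j$ would preserve $\Pi$ and $\mathsf m$. Then $\Pi$ would be the normal plane of $S_j$ and $\mathsf m=0$, which is impossible. ∎

An isometry satisfies $\partial^2\iota=\Gamma\,\partial\iota-\Gamma'\,\partial\iota\,\partial\iota$, so the lemma also bounds all higher derivatives. The isometries below are therefore smooth up to every interior level set of $r$.

### 4.2. Extension from the first horizon

Proposition 3.3(b) gives an isometry $\iota$ from a neighborhood of the model bifurcate sphere to a neighborhood of $S_1$. The field $\iota^*T$ equals $\alpha\partial_t+\beta\partial_\phi$, after a choice of axis if $a=0$. If $\alpha=0$, it would vanish where the axis meets $\iota^{-1}(\Sigma^\circ)$, contradicting positivity of the lapse. We may thus normalize $\alpha=1$.

Near its boundary, $\iota^{-1}(\Sigma^\circ)$ projects along $T$ to $(r_1,r_1+\delta)\times\mathbb S^2$ by a proper local diffeomorphism, hence by a diffeomorphism. So $\iota$ extends $T$-equivariantly to an isometry of $\{r<r_1+\delta\}$ onto a neighborhood of the end of $\mathbf E$ at $S_1$.

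By Lemma 3.4, Proposition 3.3(a) and Lemma 4.1, $\iota$ extends as a local isometry to $\{r<r_*\}$.

### 4.3. Extension along the axis

On the half-axis $\theta=0$ the field $T$ is timelike. By (K2) and Lemma 4.1, $\iota$ continues to a $T$-invariant neighborhood of this half-axis for all $r\in(r_1,r_2)$. Let $\mathcal L\subset\Sigma$ be the limit set of the projected image of the half-axis as $r\to r_2$. It is nonempty, compact and connected.

**Lemma 4.2.** *Every point of $\mathcal L\cap\Sigma^\circ$ lies on a singular orbit. If $\mathcal L\subset S_j$, then $\iota^*K_j$ is a nonzero multiple of $K_2^0$.*

*Proof.* On the model axis, $T\in\Pi$. The map $\nabla T$ acts as a boost on $\Pi$ and as a rotation on $\Pi^\perp$. As $r\to r_2$, we have $\chi\to0$, the boost rate tends to the surface gravity $\kappa_2\ne0$, and the rotation rate tends to $\pm\Omega_2$.

Let $p\in\mathcal L\cap\Sigma^\circ$. Since $\lambda$ has a nonzero limit, $\Pi$ is continuous at $p$. So $T(p)$ is a nonzero null vector in $\Pi$, and $\nabla_TT=\pm\kappa_2T$.

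Now let $\mathcal L\subset S_j$. The image of the half-axis eventually lies in $\mathcal C_j$, so $K=\iota^*K_j$ is a Killing field of the model. Consider the scalars $g(K,K)$, $\nabla K\cdot\nabla K$ and $\nabla K\cdot{*\nabla K}$. At the pole of the bifurcate sphere $r=r_2$ they take the values that they have for $K_j$ on $S_j$.

The first scalar shows that $K$ vanishes at that pole. Hence $K=\alpha'K_2^0+\beta'\partial_\phi$, also when $a=0$. The other two give $\alpha'^2\kappa_2^2-\beta'^2=1$ and $\alpha'\beta'=0$. Therefore $\beta'=0$. ∎

### 4.4. Proof of Theorem 2.1

By (NS) and Lemma 4.2, $\mathcal L$ lies in a single sphere $S_j$. This is the only use of (NS).

Choose $\delta$ so small that $0<-g(\iota^*K_j,\iota^*K_j)<\delta_0/2$ on $\{r>r_2-\delta\}$. A continuation of $\iota$ along a path in this set cannot leave the collar $\mathcal C_j$. By (K2) and Lemma 4.1, $\iota$ continues to the whole set. Its image tends to $S_j$ as $r\to r_2$. Using $-r$, we then extend it backwards to $\{r>r_*\}$.

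For some $r'\in(r_1,r_2)$ we now have local isometries on $\{r<r'\}$ and on $\{r>r'\}$. Both are smooth up to $r=r'$, and they agree near the half-axis. Along a curve in $\{r=r'\}$, the 1-jet of either map solves the same ordinary differential equation, which expresses that the map preserves parallel transport. The 1-jets therefore agree on the whole hypersurface. The glued map is a $C^1$ local isometry, hence smooth.

The induced map $(r_1,r_2)\times\mathbb S^2\to\Sigma^\circ$ is a proper local diffeomorphism, and so a covering. Its two ends cover the ends of $\Sigma^\circ$ at $S_1$ and $S_j$. The maxima of $|\lambda|$ on these spheres are $2M/r_1^3$ and $2M/r_2^3$, so $j\ne1$. By Section 4.2 the covering then has degree one. Thus $\iota:\mathbf E_{M,a}\to\mathbf E$ is an isometry and $m=2$. ∎

## 5. Extension of the rotational vectorfield

In this section and the next, $(g_n,T_n)$ are regular stationary solutions with common bounds. They converge smoothly to a solution whose stationary region is $\mathbf E_{M,a}$, with $a\neq0$. All statements are for large $n$. To prove Theorem 2.3, it suffices by compactness to show that $g_n$ is Kerr–de Sitter.

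We identify all the stationary regions with $\mathbb R\times\Sigma^\circ=\mathbf E_{M,a}$. After a constant rescaling, $T_n=T=\partial_t+\beta\partial_\phi$. Label the boundary spheres so that $r\to r_i$ at $S_i$. By Lemma 4.2, the Hawking vectorfields of the limit are multiples of $K_1^0$ and $K_2^0$.

**Proposition 5.1.** *The metric $g_n$ has a Killing field $Z_n$ on its stationary region, commuting with $T$, with the following properties.*

(a) *Along $\Sigma$, the 1-jet of $Z_n$ converges smoothly, up to the boundary, to that of $\partial_\phi$.*

(b) *Every Killing field of $g_n$ on the stationary region or on a collar lies in the span of $T$ and $Z_n$.*

(c) *$Z_n$ vanishes on two arcs in $\Sigma$ that converge smoothly to the two half-axes.*

### 5.1. Extension away from $r_*$

Since $a\ne0$, we have $\Omega_1\ne\Omega_2$. Suppose $\Omega_1\neq0$; otherwise reverse the radial direction. Then $r_*>r_1$, and $T_n$ restricts to a nontrivial Killing field of the sphere $S_1$, which has two zeros.

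Subtract from $T_n$ the multiple of the Hawking vectorfield that has the same boost at one of these zeros, and rescale. We obtain a Killing field $Z_n$ whose time-$2\pi$ flow fixes that zero to first order. This flow is therefore the identity near $S_1$. With the right sign, $Z_n\to\partial_\phi$ on a fixed collar.

Fix a small $\delta>0$. By Lemma 3.4, stability of pseudoconvexity and Proposition 3.3(a), $Z_n$ extends to a Killing field $Z_n^-$ on $\{r<r_*-\delta\}$. If $r_*=r_2$, this set meets the second collar, and (K2) completes the extension.

If $r_*<r_2$, use (K2) to continue $Z_n$ along a tube around the half-axis $\theta=0$, in which $T$ is timelike, and then over the second collar. Next extend it backwards, using $-r$, to a Killing field $Z_n^+$ on $\{r>r_*+\delta\}$.

Suppose $T$ is timelike on $\{r=r_*\}$. For small $\delta$, the field $Z_n^-$ then extends to $\{r<r_*+2\delta\}$. It agrees with $Z_n^+$ in the tube, hence on the connected overlap, and the extension is complete.

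In the remaining case the ergoregions meet. If $P(r_*^2)=0$, then $a\beta<1$ and (3.2) is positive definite at $r=r_*$, so $T$ would be timelike there. Hence the second alternative of Lemma 3.4 holds. We work on the slab $\mathcal A=\{|r-r_*|\le2\delta\}$.

### 5.2. Pseudoconvexity near the trapped set

Write $\chi_-=\max(-\chi,0)$. Let $T$-invariant metrics $g_n$ converge smoothly to $g$ on $\mathcal A$. We seek $T$-invariant functions $y_n\to r-r_*$ in $C^3$ such that, for some functions $\mu_n$ and numbers $\epsilon_n\to0$,
$$\big|(\nabla^2y_n-\mu_ng_n)|_{\mathcal P_{y_n}}\big|\le\epsilon_n\,\chi_-\qquad\text{on }\{y_n=0\}. \tag{5.1}$$
Here $\nabla$, $\mathcal P_{y_n}$ and $\chi$ refer to $g_n$. In the ergoregion, (5.1) says that $\{y_n=0\}$ is ruled by null geodesics orthogonal to $T$.

**Lemma 5.2.** *If* (5.1) *holds, then on $\mathcal A$ the function $y_n$ is $T$-pseudoconvex where $y_n<0$, and $-y_n$ is $T$-pseudoconvex where $y_n>0$.*

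*Proof.* Otherwise, along a subsequence, there are points $p_n$ with $y_n(p_n)\neq0$ and normalized null vectors $k_n\in\mathcal P_{y_n}$ such that
$$\nabla^2y_n(k_n,k_n)/y_n(p_n)\le0 .$$
We may assume $(p_n,k_n)\to(p,k)$. By Lemma 3.4, $r(p)=r_*$.

Let $p_n'$ be the point of $\{y_n=0\}$ on the radial line through $p_n$. Since $k_n$ exists, $\chi(p_n)\ge0$. Hence $\chi_-(p_n')\le C|y_n(p_n)|$. Since $g$ does not vanish identically on any two-plane, (3.3) and (5.1) also give $\mu_n(p_n')\to\mu(p)$.

Trivialize $\mathcal P_{y_n}$ along the radial line by frames converging in $C^1$, and consider the form $\nabla^2y_n-\mu_n(p_n')g_n$. At $p_n'$ it is $o(|y_n(p_n)|)$, by (5.1). Its radial derivative converges uniformly to that of the model. By (3.3) and $g(k,k)=0$, the quotient above therefore tends to
$$\frac{\Delta U''(r_*)}{2|q|^4}\,g(k,\partial_\phi)^2>0,$$
a contradiction. ∎

**Lemma 5.3.** *Suppose in addition that the $g_n$ are $\partial_\phi$-invariant and block diagonal with respect to $(t,\phi)$ and $(r,\theta)$. Then* (5.1) *holds for functions $y_n=r-\eta_n(\theta)$, where $\eta_n\to r_*$ in $C^3$ and $\eta_n=r_*$ near the poles.*

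The metrics in this lemma need not satisfy (1.1).

*Proof.* **Step 1: the model dynamics.** Set $\xi_\phi=1$ and $U_*=U(r_*)$. Then (3.2) is the sum of a radial Hamiltonian with a saddle at $(r_*,0)$ and the angular Hamiltonian
$$H^{\rm a}=\Delta_\theta\xi_\theta^2+B-U_* .$$
Write
$$P(r^2)^2-U_*\Delta=c_4r^4+c_2r^2+2MU_*r+c_0,\qquad c_4>0 .$$
The derivative vanishes at $r_*>0$, so $c_2<0$. Since $B=P(-x^2)^2/\Theta$, the same coefficients give
$$B-U_*=\frac{c_4x^4+|c_2|x^2+c_0}{\Theta}.$$
As $T$ is not timelike on all of $\{r=r_*\}$, we have $c_0\le0$. So $\{H^{\rm a}=0\}$ is either a single periodic orbit or a nondegenerate minimum. For small $e_0$, the set $\{|H^{\rm a}|\le3e_0\}$ is an annulus or a disc filled by periodic orbits and at most one center.

**Step 2: the invariant surface.** Let $H_n$ be the restriction of $|q|^2g_n^{-1}$ to $\xi(T)=0$, $\xi_\phi=1$. It is even in $(\xi_r,\xi_\theta)$ and converges to $H$.

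Embed the annulus or disc in a two-sphere, and extend $H^{\rm a}$ to a function with exactly two critical points, both nondegenerate. Cut off $H_n-H$ outside $\{|H^{\rm a}|\le2e_0\}$. For the model flow, the sphere $\{r=r_*,\ \xi_r=0\}$ is invariant. The linearized flow grows at most linearly along it and is hyperbolic in the normal directions. It is thus $k$-normally hyperbolic for every $k$.

Fix a large $k$. By the persistence theorem for such manifolds [HPS, Theorem 4.1], the orbits of $H_n$ that stay near this sphere for all time fill a $C^k$ graph over it, converging to it in $C^k$. On the part of the graph where $|H_n|\le e_0$ the cutoff has no effect. That part is therefore invariant under $(\xi_r,\xi_\theta)\mapsto(-\xi_r,-\xi_\theta)$.

So $r$ and $H_n$ are even functions of $\xi_\theta$ there, and $\xi_r$ is odd. By Whitney's theorem on even functions [Wh],
$$r=\hat R(\theta,u),\qquad H_n=\hat H(\theta,u),\qquad u=\xi_\theta^2 .$$
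Extend $\hat R$ and $\hat H$ to slightly negative $u$, so that $\hat R\to r_*$ and $\hat H\to\Delta_\theta u+B-U_*$ in $C^4$.

For small $e$ and for $\theta$ near $\{B\le U_*\}$, solve $\hat H(\theta,u)=e$ for $u=u(\theta,e)$. Put $\eta^e(\theta)=\hat R(\theta,u(\theta,e))$. The orbit of energy $e$ in the graph lies over $\{u(\theta,e)\ge0\}$ and satisfies $r=\eta^e(\theta)$.

**Step 3: the estimate.** Let $y^e=r-\eta^e(\theta)$. At a point of $\{y^e=0\}$, parametrize the line $\{H_n,y^e\}=0$ by $\xi_\theta$. On this line
$$H_n=h_2\xi_\theta^2+h_0,\qquad \{H_n,\{H_n,y^e\}\}=d_2\xi_\theta^2+d_0,\qquad h_2>0 .$$
Define $\mathcal D(\theta,e)=d_0+d_2(e-h_0)/h_2$. This function vanishes identically in the model, so $\mathcal D\to0$ in $C^1$. By Step 2 it vanishes wherever $u(\theta,e)\ge0$. Since $\partial_eu$ is bounded below by a positive constant,
$$|\mathcal D(\theta,0)|\le o(1)\max(-u(\theta,0),0).$$

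Where $u=u(\theta,0)$ is negative, $|u|$ is comparable to $\hat H(\theta,0)$. This is the value of $H_n$ at $r=\hat R(\theta,0)$, $\xi_r=\xi_\theta=0$, and it differs from $h_0$ by $o(|u|)$. Moreover $h_0$ is a bounded positive multiple of $-\chi$. Hence $|\mathcal D(\theta,0)|\le o(1)\chi_-$.

On $\mathcal P_{y^0}$, the double bracket equals $4|q|^4\nabla^2y^0$ plus a multiple of the metric. Both forms are diagonal in $(\xi_\theta,\xi_\phi)$, and $\mathcal D(\theta,0)$ measures their failure to be proportional. This gives (5.1) near $\{B\le U_*\}$.

Finally, cut off $\eta^0-r_*$ in the region where $\chi_-$ is bounded below. There (5.1) follows from (3.3) by convergence. ∎

### 5.3. Proof of Proposition 5.1

We complete the extension when the ergoregions meet. Extend $Z_n^-$ over a neighborhood of $\mathcal A$ by Killing transport along radial lines. The resulting field $\tilde Z$ commutes with $T$ and converges smoothly to $\partial_\phi$. It is not yet known to be Killing.

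View $\mathcal A$ as a subset of $\mathbb R\times\mathbb R^3$. Let $\mathsf R_s$ be the linear rotation generated by $\partial_\phi$, and let $\mathsf F_s$ be the flow of $\tilde Z$. Bochner's averaging map
$$\frac1{2\pi}\int_0^{2\pi}\mathsf R_{-s}\circ\mathsf F_s\,ds$$
converges smoothly to the identity and preserves $T$. It carries $\tilde Z$ to $\partial_\phi$ along every $2\pi$-periodic orbit. We use it as a change of coordinates on a neighborhood of $\mathcal A$.

Average $g_n$ over $\phi$. Let $\tilde g_n$ be the block diagonal metric with the same metric on the $(t,\phi)$-orbits and the same quotient metric as this average. Apply Lemma 5.3 to $\tilde g_n$, obtaining $y_n$.

Suppose that $\tilde Z$ is Killing on $\{y_n<c\}$, where $c\le0$; this holds for $c=-3\delta/2$. Its time-$2\pi$ flow is an isometry that is the identity on an open set. So $\tilde Z=\partial_\phi$ on $\{y_n<c\}$.

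For two commuting Killing fields of an Einstein metric, the twist scalars $*(T\wedge\tilde Z\wedge dT)$ and $*(T\wedge\tilde Z\wedge d\tilde Z)$ are constant. Here they vanish on the axis. The planes orthogonal to the orbits are therefore integrable. Hence $g_n$ is locally isometric to $\tilde g_n$ on $\{y_n\le c\}$, by maps preserving $T$ and $y_n$.

If $c<0$, Lemma 5.2 for $\tilde g_n$ now shows that $y_n$ is $T$-pseudoconvex for $g_n$ on $\{y_n=c\}$. The Killing field extends past this level, and the extension equals $\tilde Z$ by (K1). It follows that $\tilde Z$ is Killing on $\{y_n<0\}$.

The local isometries with $c=0$ then show that (5.1) holds for $g_n$ itself. Lemma 5.2 requires no axial symmetry, so $-y_n$ is $T$-pseudoconvex for $g_n$ on $\{y_n>0\}$. Thus $Z_n^+$ extends to $\{y_n>0\}$.

The two fields are smooth up to $\{y_n=0\}$ and agree in the tube. By Killing transport along this connected hypersurface, their 1-jets agree on all of it. They glue to a global Killing field $Z_n$.

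It remains to check (a)–(c), in all cases. Property (a) follows from (K1). If (b) failed, three independent normalized Killing jets would converge to three independent Killing fields of $\mathbf E_{M,a}$, which is impossible.

For (c), apply the implicit function theorem to the two components of $Z_n$ normal to the limiting axis. Their common zeros form two arcs converging smoothly to the half-axes. The field $Z_n$ vanishes at the end of each arc on $S_1$. Near any of its zeros, its zero set is a totally geodesic timelike surface, which meets $\Sigma$ in a curve. The zeros are thus open and closed in each arc. ∎

## 6. Proof of Theorem 2.3

We drop the index $n$. The operator $\mathcal W$ has a simple eigenvalue $\lambda$ near $\Sigma$, converging smoothly to that of the model. Define $q$ by $\lambda=2M/q^3$, with $q\to r+ix$, and put $A=\nabla q/q$.

### 6.1. The Weyl tensor is of type D

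At every point of $\Sigma^\circ$, the span of $T$ and $Z$ contains a uniformly bounded unit timelike vector. In the collars this is the normalized Hawking vectorfield, and elsewhere it follows from convergence. Define
$$\rho^2=g(T,Z)^2-g(T,T)\,g(Z,Z),\qquad L=\nabla\log\rho .$$
Then $\rho>0$ wherever $T$ and $Z$ are independent.

As in Section 5.3, the planes orthogonal to the orbits are integrable. Hence there is a local isometry that fixes these planes and reverses the orbits. Let $J_2$ be the self-dual form with $J_2^2=-1$ associated with the plane of the orbits. The reflection acts as $+1$ on $J_2$ and as $-1$ on $J_2^\perp$, so $J_2$ is an eigenform of $\mathcal W$.

The eigenform $J_3$ of $\lambda$ is either parallel or orthogonal to $J_2$. It is orthogonal in the model, hence also here. With $J_1=J_2J_3$ we obtain a smooth, uniformly bounded eigenframe on $\{\rho>0\}$. Write the eigenvalues as
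$$\lambda_1=\tfrac12(w-\lambda),\qquad\lambda_2=-\tfrac12(w+\lambda),\qquad\lambda_3=\lambda .$$

**Lemma 6.1.** *On $\{\rho>0\}$, the function $v=q^2w$ satisfies $\Box v=Vv$, where*
$$V=4|L|^2+O(1+|L|)$$
*uniformly in $n$. On compact subsets of the limiting set $\{\rho>0\}$, the potential $V$ converges to $4|L|^2+6\Lambda$.*

*Proof.* An Einstein metric satisfies [De]
$$\operatorname{div}\mathcal W=0,\qquad\Box\mathcal W=2\Lambda\mathcal W-6\mathcal W^2+2\operatorname{tr}(\mathcal W^2)\operatorname{Id}.$$
These identities are algebraic in the jets of the metric, so they hold in Lorentzian signature after complexification. Write $\nabla J_i=\sum_ja_{ij}\otimes J_j$, and set $X_{ij}=-J_iJ_ja_{ij}^\sharp=X_{ji}$. The identities become
$$\nabla\lambda_i=\sum_j(\lambda_j-\lambda_i)X_{ij},$$
$$\Box\lambda_i=2\Lambda\lambda_i-6\lambda_i^2+2\sum_j\lambda_j^2+2\sum_j(\lambda_i-\lambda_j)\,X_{ij}\cdot X_{ij}.$$

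We also have $\operatorname{div}J_2=J_2(X_{12}+X_{23})$. On the other hand, $J_2$ is parallel in directions orthogonal to the orbits, and the orbits have mean curvature vector $-L$. So $\operatorname{div}J_2=J_2L$, and
$$X_{12}=L-X_{23}. \tag{6.1}$$

Put $X=X_{12}$ and $X_\pm=X_{13}\pm X_{23}$. The eigenvalue identities give
$$X_+=2A+\frac{w}{3\lambda}X_-,\qquad 3\lambda X_-=2\nabla w+(4X+X_+)w,$$
$$\Box w=\Big(2\Lambda+6\lambda+4X\cdot X+\tfrac12X_+\cdot X_++\tfrac12X_-\cdot X_-\Big)w-3\lambda\,X_+\cdot X_- .$$
Substituting the first two relations into the last term, we obtain $\Box v=Vv$ with
$$V=2\Lambda+6\lambda+4X\cdot X-4X\cdot X_+-\tfrac12X_+\cdot X_++\tfrac12X_-\cdot X_--\frac{2}{3\lambda}X_-\cdot\nabla w+\frac{\Box(q^2)}{q^2}.$$

The vectors $X_\pm$ are built from components of $\nabla J_3$ in a bounded frame, and $\nabla w$ from components of $\nabla\mathcal W$. They are therefore bounded. With (6.1), this proves the first claim.

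In the limit $w=0$, $X_-=0$, $X_+=2A$ and $X=L-A$. Hence
$$V=2\Lambda+6\lambda+4|L|^2-16\,L\cdot A+12\,A\cdot A+2\,\Box q/q .$$
In the model, $\rho^2$ is a constant multiple of $\Delta\Theta$. On invariant functions $\Box=|q|^{-2}(\partial_r\Delta\partial_r+\partial_x\Theta\partial_x)$. Expanding the polynomials gives
$$q(\Delta'+i\Theta')-2(\Delta-\Theta)=2M\bar q-\tfrac{2\Lambda}3q^2|q|^2 .$$
Consequently
$$\Box q/q=2L\cdot A=2A\cdot A+\lambda-\tfrac23\Lambda,$$
and so $V=4|L|^2+6\Lambda$. ∎

**Proposition 6.2.** *For large $n$, $\mathcal W$ is of type D along $\Sigma$.*

*Proof.* We first show that $\operatorname{Re}V>0$ on $\{\rho>0\}$. By Lemma 6.1, it suffices to show that $|L|$ is uniformly large near the axis and near $\partial\Sigma$.

By Proposition 5.1(c), near a pole there are smoothly converging coordinates $(d,\mathsf y)\in[0,\infty)\times\mathbb R^2$ on $\Sigma$, with boundary $d=0$ and axis $\mathsf y=0$. The bivector $T\wedge Z$ is a constant multiple of $K_j\wedge Z$. The field $K_j$ vanishes simply at $d=0$, and $Z$ vanishes simply at $\mathsf y=0$. Hence
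$$\rho^2=d^2\,f_{kl}(d,\mathsf y)\,\mathsf y^k\mathsf y^l,$$
with $f$ uniformly smooth and positive definite. Differentiating gives $|L|\ge c\,(d^{-1}+|\mathsf y|^{-1})-C$. At other points of the axis or the boundary, the same argument applies with one factor omitted.

The function $w^2=2\operatorname{tr}(\mathcal W^2)-3\lambda^2$ is smooth on $\Sigma$, so $|v|$ is continuous there. At every point of $\Sigma$ outside $\{\rho>0\}$ some nontrivial Killing field vanishes, and so $v=0$ by Section 3.1.

If $v\not\equiv0$, then $|v|^2$ has a positive maximum in $\{\rho>0\}$. The function $v$ is invariant under $T$ and $Z$, and the planes orthogonal to the orbits are spacelike. At the maximum, therefore,
$$0\ge\Box|v|^2=2\operatorname{Re}V\,|v|^2+2\nabla v\cdot\nabla\bar v>0,$$
a contradiction. ∎

### 6.2. The data of the bifurcate sphere

On an Einstein space of type D, $J_3\nabla q$ is a complex Killing field [WP, HS]. By Proposition 5.1(b), its restriction to $S_1$ is a constant multiple of $Z$. On $S_1$, the plane $\Pi$ is normal to $S_1$ and $J_3$ rotates the tangent plane.

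Write the induced metric as
$$\gamma=R^2\big(f^{-1}dz^2+f\,d\phi^2\big),\qquad z\in[-1,1],\qquad f(\pm1)=0,\quad f'(\pm1)=\mp2,$$
with $Z=\partial_\phi$ and $R$ constant. Then $dq$ is a constant multiple of $dz$. Hence
$$\lambda=C(1+\nu z)^{-3},\qquad C,\nu\in\mathbb C .$$

The sphere is totally geodesic. The Gauss and Ricci equations give
$$-\frac{f''}{2R^2}=\frac\Lambda3+\operatorname{Re}\lambda,\qquad\varpi=\pm\operatorname{Im}\lambda\;\mathrm{vol}_\gamma,$$
with a sign fixed by the orientation. The form $\varpi$ is exact. Together with the boundary conditions on $f$, this gives
$$\int_{-1}^1\lambda\,dz=2\Big(R^{-2}-\frac\Lambda3\Big),\qquad\operatorname{Re}\int_{-1}^1z\lambda\,dz=0 .$$
Direct integration gives $\int\lambda\,dz=2C(1-\nu^2)^{-2}\neq0$ and $\int z\lambda\,dz=-\nu\int\lambda\,dz$. Hence
$$\nu=i\tau,\quad\tau\in\mathbb R,\qquad C=(1+\tau^2)^2\Big(R^{-2}-\frac\Lambda3\Big).$$
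The data of $S_1$ are thus determined by $(R,\tau)$.

For a Kerr–de Sitter horizon of radius $r_i$,
$$\tau=\frac a{r_i},\qquad R^2=\frac{r_i^2(1+\tau^2)}{1+\Lambda\tau^2r_i^2/3}.$$
Since $r_i$ is a simple root, $(M,a)\mapsto(r_i,a)$ is a local diffeomorphism. The displayed formulas show that $(r_i,a)\mapsto(R,\tau)$ is one as well. So $g_n$ satisfies (H1) for subextremal parameters $(M_n,a_n)\to(M,a)$.

It also satisfies (NS), by Lemma 3.1 applied to the timelike combinations of $T$ and $Z$. Theorem 2.1 now proves Theorem 2.3. ∎

## 7. Proof of Theorem 2.2

We need one further fact in order to pass to the limit in condition (NS).

**Lemma 7.1.** *Let a regular stationary solution satisfy* (H1) *with $a\ne0$. Suppose that the set $\mathcal L$ of Section 4.3 contains a point $p\in\Sigma^\circ$. Then every regular stationary solution sufficiently close to it in $C^\infty$ has a singular orbit.*

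*Proof.* We have $\nabla\chi=-2\nabla_TT$, which is orthogonal to $T$. A point of $\{\chi=0\}$ where $d\chi\ne0$ therefore lies on a singular orbit exactly when $\nabla\chi$ is parallel to $T$, or equivalently when $\nabla\chi$ is null. By Lemma 4.2, $\nabla\chi=-2\kappa T$ at $p$, with $\kappa\neq0$.

**Case 1: $\Omega_2\ne0$.** Near $p$, the set $\{\chi=0\}$ is a smooth surface in $\Sigma^\circ$. Its tangent plane at $p$ is $T^\perp/T\cong\Pi^\perp$. Over this surface, $\nabla\chi$ defines a section of $T^\perp/T$ that vanishes at $p$. Its linearization there is the bilinear form
$$\nabla^2\chi(e,e')+2\kappa\,g(\nabla_eT,e'),\qquad e,e'\in\Pi^\perp .$$
The first term is a multiple of the metric, because this holds on the model axis by rotational symmetry. The second is $\pm2\kappa\Omega_2$ times the area form. The zero is thus nondegenerate, and it persists by the implicit function theorem.

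**Case 2: $\Omega_2=0$.** Now $r_*=r_2$, so Section 4.2 defines $\iota$ on all of $\mathbf E_{M,a}$. Let $\mathcal L'\ni p$ be the limit set of its projected image as $r\to r_2$. It is compact and connected.

At a point of $\mathcal L'\cap\Sigma^\circ$, the scalar invariants show that $\chi=0$, that $\nabla\chi\cdot\nabla\chi=0$, and that $\nabla T$ is a nonzero pure boost. The kernel of a boost is spacelike, so $d\chi\neq0$ and the orbit is singular. By Lemma 3.1, $\mathcal L'$ avoids the collars. Being connected, it lies in $\Sigma^\circ$.

For small $\epsilon>0$, the component of the model level set $\{\chi=-\epsilon\}$ near $r=r_2$ is a sphere. It covers a compact component of $\{\chi=-\epsilon\}$ near $\mathcal L'$. Following the gradient flow of $\chi$ on $\Sigma^\circ$, we obtain a compact regular component of $\{\chi=0\}$ with finite fundamental group. Such a component persists under perturbation.

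For the perturbed solution, let $\vartheta=*(T\wedge dT)$ be the twist form. It is closed by (1.1) and descends to $\Sigma^\circ$. On $\{\chi=0\}$, the Ernst form $d\chi+i\vartheta$ has vanishing square; see [F, §4.1]. The restriction of $\vartheta$ to our compact surface is exact, so it has a zero. At this zero $\vartheta=c\,d\chi$ for some real $c$, and therefore
$$(1+ic)^2\,\nabla\chi\cdot\nabla\chi=0 .$$
So $\nabla\chi$ is null there, and the orbit is singular. ∎

*Proof of Theorem 2.2.* Suppose the theorem fails. Then there are solutions $(g_n,T_n)$ that obey the bounds $\mathsf A$, satisfy (NS) and (H2) with $\varepsilon\to0$, and are not subextremal Kerr–de Sitter. A subsequence converges smoothly to a regular stationary solution.

The diffeomorphisms in (H2) subconverge to a distance-preserving map of spheres, which is smooth by the Myers–Steenrod theorem. The functions $\varpi/\mathrm{vol}_\gamma$ converge uniformly. Hence the limit satisfies (H1).

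Since the $g_n$ satisfy (NS), Lemma 7.1 shows that the set $\mathcal L$ of the limit lies in $\partial\Sigma$. By Section 4.4, the stationary region of the limit is $\mathbf E_{M,a}$. Theorem 2.3 now shows that $g_n$ is subextremal Kerr–de Sitter for large $n$, a contradiction. ∎
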